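\documentclass[12pt]{article}
\usepackage[top=2.54cm, bottom=2.54cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Max-Cuts and bisections of graphs\\ without small dense subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The surplus of a graph with $m$ edges is the amount by which its largest cut exceeds $m/2$. We show that for every $\epsilon>0$ and \emph{every} graph $H$ of sufficiently large average degree, there are arbitrarily large $H$-free graphs with surplus at most $m^{2/3+\epsilon}$. This disproves the conjecture of Alon, Krivelevich and Sudakov on Max-Cuts of $K_{s,t}$-free graphs for all large $s$. It also shows that the $m^{3/4}$ conjecture of Alon, Bollob\'as, Krivelevich and Sudakov fails for every $H$ whose degeneracy exceeds an absolute constant, including bipartite graphs of arbitrarily large girth. For minimum bisections, we prove that $2/3$ is the exact limiting exponent: every large $K_{s,t}$-free graph with $m$ edges and minimum degree at least $s$ has a bisection of size at most $m/2-\Omega(m^{2/3})$, and no larger exponent works for all $s$.
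\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple. A graph $G$ is \emph{$H$-free} if no subgraph of $G$ is isomorphic to $H$. A \emph{cut} of $G$ is a partition $(V_0,V_1)$ of $V(G)$, and its \emph{size} is the number of edges joining $V_0$ to $V_1$. A cut with $||V_0|-|V_1||\le 1$ is a \emph{bisection}. If $G$ has $m$ edges and its largest cut has size $m/2+x$, then $x$ is the \emph{surplus} of $G$. The \emph{degeneracy} of a graph is the largest minimum degree of its subgraphs.

Edwards \cite{Edw} proved that the surplus is always $\Omega(m^{1/2})$, and complete graphs attain this order. Erd\H{o}s and Lov\'asz raised the question of how much more is guaranteed when a fixed subgraph is forbidden. For triangle-free graphs, Shearer \cite{She} obtained the surplus
\begin{equation}\label{shearer}
\Omega\Big(\sum_{v\in V(G)}\sqrt{d(v)}\Big),
\end{equation}
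which is always $\Omega(m^{3/4})$, and Alon \cite{Alo96} determined the optimal order $m^{4/5}$. The central conjecture of the area predicts similar behaviour for every forbidden graph.

\begin{conjecture}[Alon, Bollob\'as, Krivelevich and Sudakov \cite{ABKS}]\label{conj-ABKS}
For every graph $H$ there is $\epsilon>0$ such that every $H$-free graph with $m$ edges has surplus $\Omega(m^{3/4+\epsilon})$.
\end{conjecture}

Conjecture \ref{conj-ABKS} holds for all cycles \cite{AKS,GJS}. For general $H$, Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} proved the lower bound $\Omega(m^{0.51})$. Janzer, Tomon and Yip \cite{JTY} improved the exponent, and Yip \cite{Yip} reached $m^{0.614-o(1)}$.

Excluding a bipartite graph is a much stronger restriction than excluding a large clique, and here there is a more precise prediction. It is what \eqref{shearer} would give in combination with the K\H{o}v\'ari--S\'os--Tur\'an Theorem.

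\begin{conjecture}[Alon, Krivelevich and Sudakov \cite{AKS}]\label{conj-AKS}
For fixed $t\ge s\ge 2$, every $K_{s,t}$-free graph with $m$ edges has surplus $\Omega(m^{(3s-1)/(4s-2)})$.
\end{conjecture}

The cases $s=2,3$ were proved in \cite{AKS}, and Wu and Li \cite{WL} obtained a partial result for $s=4$.

For bisections one may look for deviations from $m/2$ in either direction. Bollob\'as and Scott \cite{BS} posed the general problem.

\begin{problem}[Bollob\'as and Scott \cite{BS}]\label{prob-BS}
How large a bisection, and how small a bisection, must a graph have?
\end{problem}

On the side of large bisections, Hou, Wu and Zhong \cite{HWZ} proved that in connected $\{C_4,C_6\}$-free graphs with minimum degree at least 2, the gain \eqref{shearer} is achieved by a bisection. Hou, Lin and Zeng \cite{HLZ} then found bisections of size $m/2+\Omega(m^{(2k+1)/(2k+2)})$ in $C_{2k}$-free graphs with minimum degree at least $k$. Both papers ask for an extension to forbidden complete bipartite graphs. On the side of small bisections, work of Alon \cite{Alo97} and of R\"aty, Sudakov and Tomon \cite{RST} led to the following result for regular graphs.

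\begin{theorem}[Janzer, Tomon and Yip \cite{JTY}]\label{thm-JTY}
For fixed $\epsilon>0$, every $d$-regular graph on $n$ vertices with $1\le d\le (1/2-\epsilon)n$ has a bisection of size at most $dn/4-\Omega(d^{1/3}n)$.
\end{theorem}

In this paper, we construct graphs which avoid all small dense subgraphs at once, and whose cuts nevertheless deviate very little from $m/2$ in a prescribed direction.

\begin{theorem}\label{thm-main}
For every $\epsilon>0$ there is a constant $D=D(\epsilon)$ such that the following statements hold for every graph $H$ with average degree at least $D$.
\begin{enumerate}
\item[(i)] For infinitely many $m$, there is an $H$-free graph with $m$ edges and minimum degree at least $m^{1/2-\epsilon}$ in which every cut has size at most
\[\frac m2+m^{2/3+\epsilon}.\]
\item[(ii)] For infinitely many $m$, there is an $H$-free graph with $m$ edges and minimum degree at least $m^{1/2-\epsilon}$ in which every bisection has size at least
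\[\frac m2-m^{2/3+\epsilon}.\]
\end{enumerate}
\end{theorem}

By part (i), Conjecture \ref{conj-AKS} is false for all large $s$ and all $t\ge s$. Moreover, Conjecture \ref{conj-ABKS} can hold only for graphs $H$ whose degeneracy is below an absolute constant, so no assumption on the chromatic number or the girth of $H$ can repair it. Part (i) also shows that for large $s$ the theorem of \cite{HWZ} does not extend to $K_{s,t}$-free graphs, even with polynomial minimum degree.

Our second result shows that the exponent in part (ii) is optimal.

\begin{theorem}\label{thm-min}
For fixed $t\ge s\ge 2$, let $G$ be a $K_{s,t}$-free graph with $m$ edges and minimum degree at least $s$, where $m$ is sufficiently large. Then $G$ has a bisection of size at most
\[\frac m2-c(s)m^{2/3},\]
where $c(s)>0$ depends only on $s$.
\end{theorem}

Thus, for small bisections of $K_{s,t}$-free graphs with minimum degree at least $s$, the best exponent in Problem \ref{prob-BS} tends to $2/3$ as $s\to\infty$. The degree condition cannot be relaxed, since every bisection of $K_{s-1,n}$ contains at least half of its edges. Theorem \ref{thm-main} is proved in Section \ref{sec-main}, using a lemma whose proof is given in Section \ref{sec-key}. Theorem \ref{thm-min} is proved in Section \ref{sec-min}.

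\section{Preliminaries}

\subsection{A Boolean function}

In this subsection, we describe the building block of the construction. For $j,x\in\F_2^N$, let $\chi_j(x)=(-1)^{j\cdot x}$. Every real function $f$ on $\F_2^N$ has the Fourier expansion $f=\sum_j\widehat f(j)\chi_j$, where $\widehat f(j)=2^{-N}\sum_xf(x)\chi_j(x)$.

Call $f:\F_2^N\to\{-1,1\}$ \emph{$r$-flat} if there are linear maps $\mu:\F_2^N\to\F_2$ and $\sigma,\tau:\F_2^N\to\F_2^r$ such that
\begin{equation}\label{flat}
\mu(j)=1\quad\text{and}\quad \widehat f(j)=2^{-r}(-1)^{\sigma(j)\cdot\tau(j)}\qquad\text{whenever }\widehat f(j)\ne0.
\end{equation}
Such a function has $\widehat f(0)=0$. By Parseval's identity it has exactly $4^r$ nonzero Fourier coefficients, and so $\sum_j|\widehat f(j)|=2^r$.

\begin{lemma}\label{lem-key}
For every $K>0$ there are positive integers $N,r$ and an $r$-flat function $f:\F_2^N\to\{-1,1\}$ with the following property. If $X,Y\subseteq\F_2^N$ and $f$ is constant on $X+Y$, then
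\[|X||Y|\le 2^{2N-K(r+1)}.\]
\end{lemma}

Matrices of low rank without large constant submatrices go back to Nisan and Wigderson \cite{NW}. The additional feature that we need is that the signs of the Fourier coefficients in \eqref{flat} are given by a quadratic form of small rank.

\subsection{Useful lemmas}

We write $I$ for the identity matrix and $J$ for the all-ones matrix. The notation $M\succeq M'$ means that $M-M'$ is positive semidefinite. The operator and Frobenius norms are denoted by $\|M\|$ and $\|M\|_F$, and $M\circ M'$ is the entrywise product. By Schur's product theorem, $M\succeq0$ implies $M\circ M\succeq0$. If $G$ has $m$ edges and adjacency matrix $A$, then the cut given by $x\in\{-1,1\}^{V(G)}$ has size
\begin{equation}\label{cut}
\frac m2-\frac14x^TAx.
\end{equation}

We use a standard estimate for random matrices; see \cite[Corollary 4.4.8]{Ver}.

\begin{lemma}\label{lem-random}
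There is an absolute constant $C_0$ such that the following holds. Let $M$ be a random symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, have mean zero and lie in $[-1,1]$. Then $\|M\|\le C_0\sqrt n$ with probability at least $1-4e^{-n}$.
\end{lemma}

Call a real vector \emph{balanced} if its coordinates sum to zero. The next lemma is a weighted and balanced form of a theorem of Janzer, Tomon and Yip \cite{JTY}, and the proof is theirs.

\begin{lemma}\label{lem-bridge}
Let $A$ be a symmetric matrix indexed by $V$, and let $\Phi$ be the maximum of $x^TAx$ over balanced $x\in[-1,1]^V$. For every nonnegative diagonal matrix $Y$, there is a set $K\subseteq V$ with $\sum_{v\in K}Y_{vv}\le\Phi$ such that $z^T(Y-A)z\ge0$ for all balanced $z$ vanishing on $K$.
\end{lemma}

\begin{proof}
Consider the balanced vectors $x\in[-1,1]^V$ with $x^T(A-Y)x\ge0$; the zero vector is one of them. Choose one for which $K=\{v:|x_v|=1\}$ is largest. Then $\sum_{v\in K}Y_{vv}\le x^TYx\le x^TAx\le\Phi$.

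Suppose that a balanced $z$ vanishes on $K$ and has $z^T(A-Y)z>0$. The function $\lambda\mapsto(x+\lambda z)^T(A-Y)(x+\lambda z)$ is convex and is nonnegative at $0$. Hence it is nonnegative at an endpoint of the interval $\{\lambda:x+\lambda z\in[-1,1]^V\}$. At this endpoint more than $|K|$ coordinates equal $\pm1$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

In this section, we derive both parts of Theorem \ref{thm-main} from one spectral statement.

\begin{theorem}\label{thm-spectral}
For every $\delta>0$ there is an integer $d$ such that the following holds for each $\eta\in\{-1,1\}$ and infinitely many even $n$. There are a number $p\ge n^{-\delta}$ and a graph $G$ on $n$ vertices, with adjacency matrix $A$, such that
\begin{enumerate}
\item[(a)] every degree of $G$ lies between $pn/2$ and $2pn$;
\item[(b)] $\eta(A-pJ)\succeq-n^{1/3+\delta}I$;
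\item[(c)] every nonempty subgraph of $G$ with at most $n^{1/d}$ vertices has minimum degree less than $2d$.
\end{enumerate}
\end{theorem}

To deduce Theorem \ref{thm-main}, assume that $\epsilon<1/2$, and take $\delta=\epsilon/2$ and $D=4d$. A graph $H$ with average degree at least $4d$ has a subgraph with minimum degree at least $2d$. So $G$ is $H$-free for large $n$ by (c). By (a), we have $n^{2-\delta}/4\le m\le n^2$. For large $n$, it follows that the minimum degree is at least $m^{1/2-\epsilon}$ and that $n^{4/3+\delta}\le m^{2/3+\epsilon}$. If $\eta=1$, then (b) and $J\succeq0$ give $x^TAx\ge-n^{4/3+\delta}$ for every $x\in\{-1,1\}^n$. If $\eta=-1$, then (b) gives $x^TAx\le n^{4/3+\delta}$ for every balanced $x\in\{-1,1\}^n$. Since $n$ is even, (i) and (ii) follow from \eqref{cut}.

It remains to prove Theorem \ref{thm-spectral}. We start from a random sample of a tensor power of a Cayley graph, a device used by Alon and Szegedy \cite{AS} for nearly orthogonal vectors. Lemma \ref{lem-key} makes the small subgraphs of this sample sparse, even if an arbitrary shift is attached to each pair of vertices. The Cayley graph has large eigenvalues of both signs. We choose the shifts so that Gauss sums in characteristic two cancel these signs, and all nontrivial Fourier components become Gram matrices with the same sign $\eta$. Binary quadratic forms also underlie de Caen's construction \cite{dC}, which gives dense graphs of small surplus (see \cite{RST}).

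\subsection{The construction}

Fix an integer $g\ge\max\{2,1/\delta\}$. Let $N,r,f$ be given by Lemma \ref{lem-key} with $K=24g+1$, let $\mu,\sigma,\tau$ be as in \eqref{flat}, and put $d=2^{N+1}$. For an integer $\ell$ tending to infinity, define
\[p=2^{-\ell},\qquad k=2^{(r+1)\ell},\qquad q=k^g,\qquad n=q^3.\]
Note that $p\ge1/k=n^{-1/(3g)}\ge n^{-\delta}$. Let $\Gamma=(\F_2^N)^\ell$, and define $T:\Gamma\to\{0,1\}$ by
\[T(x_1,\ldots,x_\ell)=\prod_{i=1}^\ell\frac{1+f(x_i)}2.\]
Let $S=\{j\in\Gamma\setminus\{0\}:\widehat T(j)\ne0\}$. Since $f$ is $r$-flat,
\begin{equation}\label{R}
\widehat T(0)=p\qquad\text{and}\qquad R:=\sum_{j\in S}|\widehat T(j)|\le\Big(\frac{1+2^r}2\Big)^\ell\le k.
\end{equation}

In this section, $\tr:\F_k\to\F_2$ and $\Tr:\F_q\to\F_k$ denote the field traces. Then $\psi(z)=(-1)^{\tr(\Tr z)}$ is a nontrivial additive character of $\F_q$. Fix a basis of $\F_k$ over $\F_2$ and its dual basis with respect to $\tr$. For $j=(j_1,\ldots,j_\ell)\in\Gamma$, let $\beta(j)\in\F_k$ have coordinates $(\mu(j_i),\sigma(j_i))_{i\le\ell}$ in the first basis, and let $\gamma(j)\in\F_k$ have coordinates $(0,\tau(j_i))_{i\le\ell}$ in the second. These maps are $\F_2$-linear, and $\tr(\beta(j)\gamma(j))=\sum_i\sigma(j_i)\cdot\tau(j_i)$. By \eqref{flat},
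\begin{equation}\label{sign1}
\beta(j)\ne0\quad\text{and}\quad\widehat T(j)=|\widehat T(j)|(-1)^{\tr(\beta(j)\gamma(j))}\qquad\text{for all }j\in S.
\end{equation}

Choose $\omega\in\F_k$ with $(-1)^{\tr\omega}=\eta$. As $g\ge2$, a pair of dual bases of $\F_q$ over $\F_k$ supplies $e_1,e_2,e_1^*,e_2^*\in\F_q$ with $\Tr(e_1e_1^*)=\Tr(e_2e_2^*)=1$ and $\Tr(e_1e_2^*)=\Tr(e_2e_1^*)=0$. Omitting the argument $j$, define
\[\alpha_1=\beta^2e_1+\sqrt\beta\,e_2,\qquad\alpha_2=\gamma e_1^*+\omega\sqrt\beta\,e_2^*.\]
Squaring is an automorphism of $\F_k$, so $\alpha_1,\alpha_2:\Gamma\to\F_q$ are again $\F_2$-linear. If $\beta\ne0$, then $\Tr(\alpha_1\alpha_2/\beta)=\beta\gamma+\omega$. Therefore \eqref{sign1} becomes
\begin{equation}\label{sign2}
\widehat T(j)=\eta\,|\widehat T(j)|\,\psi(\alpha_1\alpha_2/\beta)\qquad\text{for all }j\in S.
\end{equation}
For fixed $z_1,z_2\in\F_q$, the map $j\mapsto\psi(\beta z_1z_2+\alpha_1z_1+\alpha_2z_2)$ is a character of $\Gamma$. Hence there is a unique $F(z_1,z_2)\in\Gamma$ with
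\[\chi_j(F(z_1,z_2))=\psi(\beta z_1z_2+\alpha_1z_1+\alpha_2z_2)\qquad\text{for all }j\in\Gamma.\]
Multiplying this by \eqref{sign2}, we obtain the key identity
\begin{equation}\label{factor}
\widehat T(j)\chi_j(F(z_1,z_2))=\eta\,|\widehat T(j)|\,\psi\big((\beta z_1+\alpha_2)(z_2+\alpha_1/\beta)\big)\qquad\text{for all }j\in S.
\end{equation}

Now we define a random graph $G$ on the vertex set $\F_q^3$. A \emph{block} is the set of the $q^2$ vertices with a given first coordinate. Give each vertex $v$ a uniformly random \emph{label} $x(v)\in\Gamma$. Give each pair of distinct vertices $v=(a,b,c)$ and $v'=(a',b',c')$ a \emph{shift} $y(vv')\in\Gamma$ as follows. If $a=a'$, then $y(vv')$ is uniformly random. If $a\ne a'$, then
\[y(vv')=F\Big(\frac{b+b'}{a+a'},\frac{c+c'}{a+a'}\Big).\]
All random choices are independent. Join $v$ and $v'$ if and only if
\[T\big(x(v)+x(v')+y(vv')\big)=1.\]

We show that each of (a), (b) and (c) holds with probability $1-o(1)$. Given the shifts and $x(v)$, the other vertices are joined to $v$ independently with probability $p$. Since $pn\ge n^{5/6}$, property (a) follows from Chernoff's inequality and a union bound.

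\subsection{The eigenvalues}

\begin{proposition}
With probability $1-o(1)$, the graph $G$ satisfies \textup{(b)}.
\end{proposition}

\begin{proof}
For $j\in S$ and $v=(a,b,c)$, put
\[U_j(v)=\beta b+\alpha_2a,\qquad W_j(v)=c+\alpha_1a/\beta,\]
and define a real vector $\varphi_{j,v}$, indexed by $(\xi,\zeta)\in\F_q^2$, by
\[\varphi_{j,v}(\xi,\zeta)=q^{-1/2}\chi_j(x(v))\,\psi\big(a^2\xi\zeta+U_j(v)\xi+W_j(v)\zeta\big).\]
Let $v'=(a',b',c')$, and write $U=U_j(v)+U_j(v')$ and $W=W_j(v)+W_j(v')$. As $a^2+a'^2=(a+a')^2$, we have
\begin{equation}\label{inner}
\langle\varphi_{j,v},\varphi_{j,v'}\rangle=\frac{\chi_j(x(v)+x(v'))}q\sum_{\xi,\zeta}\psi\big((a+a')^2\xi\zeta+U\xi+W\zeta\big).
\end{equation}
This equals $q$ if $v=v'$. If $a=a'$ and $v\ne v'$, then $(U,W)=(\beta(b+b'),c+c')\ne(0,0)$, and \eqref{inner} vanishes. If $a\ne a'$, then the sum over $\xi$ is zero unless $\zeta=U/(a+a')^2$, and so
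\begin{equation}\label{inner2}
\langle\varphi_{j,v},\varphi_{j,v'}\rangle=\chi_j(x(v)+x(v'))\,\psi\Big(\frac{UW}{(a+a')^2}\Big).
\end{equation}
In the last case, with $z_1=(b+b')/(a+a')$ and $z_2=(c+c')/(a+a')$, we have
\begin{equation}\label{UW}
\frac U{a+a'}=\beta z_1+\alpha_2\qquad\text{and}\qquad\frac W{a+a'}=z_2+\frac{\alpha_1}\beta.
\end{equation}

Define a matrix $P$ by
\[P_{vv'}=\sum_{j\in S}|\widehat T(j)|\,\langle\varphi_{j,v},\varphi_{j,v'}\rangle.\]
It is a nonnegative combination of Gram matrices, so $P\succeq0$. Its restriction to each block is $qRI$. For $v,v'$ in different blocks, the Fourier expansion of $T$ together with \eqref{factor}, \eqref{inner2} and \eqref{UW} gives
\[A_{vv'}-p=\sum_{j\in S}\widehat T(j)\chi_j(F(z_1,z_2))\chi_j(x(v)+x(v'))=\eta P_{vv'}.\]
Consequently,
\[\eta(A-pJ)=P-qRI+\eta Z,\]
where $Z$ agrees with $A-pJ$ inside the blocks and is zero elsewhere.

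Given the labels, the pairs inside a block are edges independently with probability $p$. Apply Lemma \ref{lem-random} to each of the $q$ blocks of $Z+pI$. With probability at least $1-4qe^{-q^2}$, we get $\|Z\|\le C_0q+1$. By \eqref{R}, the least eigenvalue of $\eta(A-pJ)$ is then at least $-(qk+C_0q+1)$. Since $qk=n^{1/3+1/(3g)}$, this is at least $-n^{1/3+\delta}$ for large $\ell$.
\end{proof}

\subsection{The small subgraphs}

\begin{proposition}\label{prop-sparse}
With probability $1-o(1)$, the graph $G$ satisfies \textup{(c)}.
\end{proposition}

\begin{proof}
Fix all the shifts, so that only the labels are random. The estimates below do not depend on the values of the shifts.

Let $x_1,\ldots,x_d,z_1,\ldots,z_d$ be independent uniform elements of $\F_2^N$, and let $\rho$ be the probability that $f(x_i+z_{i'})=1$ for all $i,i'$. On this event, there are sets $X,Y$ with $f=1$ on $X+Y$ such that all $x_i$ lie in $X$ and all $z_i$ lie in $Y$. There are at most $2^{2^{N+1}}=2^d$ such pairs of sets. By Lemma \ref{lem-key},
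\begin{equation}\label{rho}
\rho\le2^d\cdot2^{-K(r+1)d}\le2^{-24g(r+1)d},\qquad\text{and so}\qquad\rho^\ell\le n^{-8d}.
\end{equation}

For a vertex $v$ and a set $B$ of $d$ other vertices, let $\pi(v,B)$ be the proportion of $z\in\Gamma$ such that $T(z+x(u)+y(uv))=1$ for all $u\in B$. This random variable depends only on the labels of $B$. It is the conditional probability, given these labels, that $v$ is joined to all of $B$. The elements $x(u)+y(uv)$ with $u\in B$ are independent and uniform, and $T$ is a product over $\ell$ coordinates. Hence $\mathbb E(\pi(v,B)^d)=\rho^\ell$. By Markov's inequality and \eqref{rho},
\[\mathbb P\big(\pi(v,B)>n^{-6}\big)\le n^{6d}\cdot n^{-8d}=n^{-2d}.\]
There are at most $n^{d+1}$ pairs $(v,B)$. Thus, with probability $1-o(1)$,
\begin{equation}\label{good}
\pi(v,B)\le n^{-6}\qquad\text{for all }v\text{ and }B.
\end{equation}

A \emph{pattern} of order $\nu$ consists of distinct vertices $v_1,\ldots,v_\nu$, a set $M\subseteq\{1,\ldots,\nu\}$ with $|M|\ge\nu/2$, and a $d$-element set $B_i\subseteq\{v_1,\ldots,v_{i-1}\}$ for each $i\in M$. The pattern \emph{occurs} if, for every $i\in M$, we have $\pi(v_i,B_i)\le n^{-6}$ and $v_i$ is joined to all of $B_i$.

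Expose the labels of $v_1,\ldots,v_\nu$ in order. The requirement for an index $i\in M$ is determined by the first $i$ labels, and has conditional probability at most $n^{-6}$ given the first $i-1$ labels. So a given pattern occurs with probability at most $n^{-3\nu}$. For $\nu\le n^{1/d}$, the number of patterns of order $\nu$ is at most $n^\nu(1+\nu^d)^\nu\le(2n^2)^\nu$. Hence the probability that some pattern of order at most $n^{1/d}$ occurs is at most $\sum_{\nu\ge1}(2/n)^\nu=o(1)$.

Finally, suppose that \eqref{good} holds and that $G$ has a subgraph with $\nu\le n^{1/d}$ vertices and minimum degree at least $2d$. In a uniformly random ordering of this subgraph, each vertex has at least $d$ earlier neighbours with probability at least $1/2$. So in some ordering at least $\nu/2$ vertices do, and a pattern of order $\nu$ occurs. This proves Proposition \ref{prop-sparse}, and with it Theorem \ref{thm-spectral}.
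\end{proof}

\section{Proof of Theorem \ref{thm-min}}\label{sec-min}

The graphs in Theorem \ref{thm-min} may be far from regular, so Theorem \ref{thm-JTY} does not apply to them. We use the following lemma instead. Its proof adapts the entrywise product method used for the second eigenvalue of regular graphs in \cite{BRST,RST}. In this section, $\tr$ denotes the trace of a matrix.

\begin{lemma}\label{lem-trace}
Let $G$ be a graph with $n$ vertices, $m$ edges, adjacency matrix $A$ and maximum degree at most $n/100$. Let $Y$ be a nonnegative diagonal matrix such that $z^T(Y-A)z\ge0$ for all balanced $z$. Then
\[m\le50\big(1+\tr Y+\sqrt{2m}\big)^{3/2}.\]
\end{lemma}

\begin{proof}
Put $w=1+\tr Y+\sqrt{2m}$ and $\Lambda=w^{1/4}$. If $n\le100w^{3/4}$, then $m\le n^2/200\le50w^{3/2}$. So assume that $n>100w^{3/4}$. Let $L=\{v:Y_{vv}\le\Lambda\}$ and $\ell=|L|$. At most $w^{3/4}$ vertices lie outside $L$, and they span at most $w^{3/2}$ edges. In particular $\ell\ge0.99n$. Thus $\Lambda$ and all the degrees are at most $\theta\ell$, where $\theta=1/99$. Write $d_L(v)$ for the number of neighbours of $v$ in $L$, and $e(L)$ for the number of edges inside $L$.

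Let $\Pi=I-J/n$, and let $\Pi_L$ be the orthogonal projection onto the balanced vectors supported on $L$, so that $\Pi\Pi_L=\Pi_L$. Define
\[B=\Pi(Y-A)\Pi\qquad\text{and}\qquad C=\Pi_L(\Lambda I-A)\Pi_L.\]
Then $B\succeq0$ and $C\succeq\Pi_LB\Pi_L\succeq0$. Also $\tr B\le\tr Y+2m/n\le w$.

We claim that $\|C\|\le3\Lambda^2$. Regard $C$ as a matrix indexed by $L$. Expanding its definition gives $C=\Lambda I-A_L+E$, where $A_L$ is the adjacency matrix of $G[L]$ and
\[E_{uv}=h_u+h_v,\qquad h_v=\frac{d_L(v)}\ell-\frac{e(L)}{\ell^2}-\frac\Lambda{2\ell}.\]
Note that $|h_v|\le\theta$. Since $A_L$ has zero diagonal and entries in $\{0,1\}$,
\begin{equation}\label{square}
(C-E)\circ(C-E)+(C-E)=(\Lambda^2+\Lambda)I.
\end{equation}
We may assume that $\lambda=\|C\|>0$. Let $z$ be a unit vector with $Cz=\lambda z$. It lies in the range of $\Pi_L$, so it is balanced. Therefore
\[z^TEz=0,\qquad z^T(E\circ E)z=2\Big(\sum_vh_vz_v\Big)^2\ge0,\]
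and
\[z^T(C\circ E)z=2\lambda\sum_vh_vz_v^2\le2\theta\lambda.\]
As $C\circ C\succeq0$, evaluating \eqref{square} at $z$ yields $(1-4\theta)\lambda\le\Lambda^2+\Lambda\le2\Lambda^2$, and the claim follows. Consequently,
\begin{equation}\label{frob}
\|B\Pi_L\|_F^2\le\|B^{1/2}\|_F^2\,\|B^{1/2}\Pi_L\|^2=\tr B\cdot\|\Pi_LB\Pi_L\|\le3w^{3/2}.
\end{equation}

Now let $uv$ be an edge with $v\in L$, and consider column $v$ of $(Y-A)\Pi_L$. Its entry in row $u$ is at most $-1+d_L(u)/\ell\le-1+\theta$. The sum of its entries is
\[Y_{vv}-d(v)-\frac1\ell\sum_{v'\in L}\big(Y_{v'v'}-d(v')\big)\ge-d(v)-\Lambda\ge-2\theta n.\]
The matrix $B\Pi_L=\Pi(Y-A)\Pi_L$ is obtained by subtracting from each column its mean. Hence $(B\Pi_L)_{uv}\le-1+3\theta$. By \eqref{frob}, at most $3w^{3/2}/(1-3\theta)^2\le4w^{3/2}$ edges meet $L$. Thus $m\le5w^{3/2}$.
\end{proof}

Let $G$ be as in Theorem \ref{thm-min}, with $n$ vertices and adjacency matrix $A$. Since $m$ is large, so is $n$. Below, $O(1)$ denotes a quantity bounded in terms of $s$ and $t$.

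First we remove the vertices of large degree. Let $X=\{v:d(v)>n/400\}$, and take $X'\subseteq X$ with $|X'|=\min\{|X|,400s\}$. Any $s$ vertices have fewer than $t$ common neighbours, so all but $O(1)$ vertices have at most $s-1$ neighbours in $X'$. It follows that
\[\sum_{v\in X'}d(v)\le(s-1)n+O(1)<sn.\]
This forces $|X'|<400s$, and hence $X'=X$. Let $G_1=G-X$ have $n_1\ge n/2$ vertices and $m_1$ edges. As $G$ has minimum degree at least $s$, only $O(1)$ vertices of $G_1$ are isolated. Thus $n\le2m_1+O(1)$. Together with $m\le m_1+(s-1)n+O(1)$, this gives $m_1\ge m/(2s)$.

Next, let $\Phi\ge0$ be the maximum of $x^TAx$ over balanced $x\in[-1,1]^{V(G)}$ vanishing on $X$. Apply Lemma \ref{lem-bridge} to the adjacency matrix of $G_1$, with
\[Y_{vv}=\frac{2(\Phi+1)}{m_1}\Big(d_{G_1}(v)+\frac{m_1}{n_1}\Big),\qquad\text{so that}\qquad\tr Y=6(\Phi+1).\]
The resulting set $K$ satisfies $\sum_{v\in K}(d_{G_1}(v)+m_1/n_1)\le m_1/2$. Hence $G_1-K$ has at least $m_1/2$ edges and at least $n_1/2\ge n/4$ vertices. Its maximum degree is at most $n/400$, so Lemma \ref{lem-trace} applies to it and gives
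\[\frac m{4s}\le50\big(7+6\Phi+\sqrt{2m}\big)^{3/2}.\]
For large $m$, we conclude that $\Phi\ge\frac17(m/(200s))^{2/3}$.

Finally we round a vector $x$ attaining $\Phi$. Call $v$ \emph{fractional} if $|x_v|<1$. While there are two fractional vertices, choose such a pair $u,v$, nonadjacent if possible. Adding $\lambda$ to $x_u$ and subtracting $\lambda$ from $x_v$ keeps $x$ balanced, and changes $x^TAx$ by $\kappa\lambda-2A_{uv}\lambda^2$ for some $\kappa$ independent of $\lambda$. Move in a direction with $\kappa\lambda\ge0$ until $u$ or $v$ ceases to be fractional. This loses nothing if $uv\notin E(G)$, and loses at most $8$ otherwise. The second case arises only when the fractional vertices form a clique, so it arises fewer than $s+t$ times.

At the end at most one vertex is fractional, and its coordinate is $0$ because $x$ is balanced. We can replace this coordinate by $1$ or $-1$ without decreasing $x^TAx$. By \eqref{cut}, we have found a bisection of size at most $m/2-\Phi/4+2(s+t)$. This proves Theorem \ref{thm-min}.

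\section{Proof of Lemma \ref{lem-key}}\label{sec-key}

For $X_0,X_1,Y_0,Y_1\in\{-1,1\}$, let
\[Q(X_0,X_1,Y_0,Y_1)=\frac12\big(X_0Y_0+X_0Y_1+X_1Y_0-X_1Y_1\big).\]
This equals $X_0Y_0$ if $Y_0=Y_1$, and $X_1Y_0$ otherwise. So $Q$ takes values in $\{-1,1\}$. Up to renaming the variables, it is the function Sort of Ambainis \cite{Amb}. Let $Q_0$ be the identity on $\{-1,1\}$, and obtain $Q_{i+1}$ by applying $Q$ to four copies of $Q_i$ on disjoint sets of variables. Thus $Q_i$ has $4^i$ variables. O'Donnell, Sun, Tan, Wright and Zhao \cite{OSTWZ} used these iterates as functions with few Fourier coefficients which are not constant on any large affine subspace. The following simple property is known from their work.

\begin{proposition}\label{prop-cert}
If fewer than $3^i$ variables of $Q_i$ are fixed, then the resulting function is not constant.
\end{proposition}

\begin{proof}
Fixing two variables does not make $Q$ constant. Indeed, fixing $X_0,X_1$ leaves $\pm Y_0$ or $\pm Y_1$, and the case of $Y_0,Y_1$ is symmetric. Fixing one variable of each kind leaves a polynomial containing the product of the other two.

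The case $i=0$ is trivial. If fewer than $3^{i+1}$ variables of $Q_{i+1}$ are fixed, then at most two of the four copies of $Q_i$ have $3^i$ or more fixed variables. By induction, the other copies can still take both values, independently of each other. So the restriction of $Q_{i+1}$ is not constant.
\end{proof}

Choose a positive integer $h$ with $(3/2)^h\ge2K$, and put $b=4h+2$ and $B=2b+1$. Define $f_0$ on $\F_2^B=\F_2\times\F_2^b\times\F_2^b$ by
\[f_0(w,u,v)=(-1)^{w+u\cdot v},\]
and define recursively
\[f_{i+1}(x_0,x_1,y_0,y_1)=Q\big(f_i(x_0),f_i(x_1),f_i(y_0),f_i(y_1)\big).\]
We show that $f=f_h$ is the required function, with $N=4^hB$.

\begin{proposition}\label{prop-flat}
The function $f_i$ is $r_i$-flat, where $r_i=2^i(b+1)-1$.
\end{proposition}

\begin{proof}
The expansion
\[f_0(w,u,v)=2^{-b}\sum_{\sigma,\tau\in\F_2^b}(-1)^{\sigma\cdot\tau}(-1)^{w+\sigma\cdot u+\tau\cdot v}\]
shows that $f_0$ is $b$-flat, the linear maps being the three coordinate projections.

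Suppose that $f_i$ is $r_i$-flat with maps $\mu,\sigma,\tau$. We have
\[f_{i+1}(x_0,x_1,y_0,y_1)=\frac12\sum_{a,c\in\{0,1\}}(-1)^{ac}f_i(x_a)f_i(y_c).\]
Write a frequency as $(j_0,j_1,j_0',j_1')$. The term indexed by $(a,c)$ is supported on the frequencies with $j_{1-a}=j_{1-c}'=0$ and $\widehat{f_i}(j_a)\widehat{f_i}(j_c')\ne0$. For such a frequency,
\[a=\mu(j_1),\qquad c=\mu(j_1'),\qquad j_a=j_0+j_1,\qquad j_c'=j_0'+j_1'.\]
In particular, the four supports are disjoint, and the coefficient of $f_{i+1}$ at this frequency is
\[2^{-2r_i-1}(-1)^{ac+\sigma(j_a)\cdot\tau(j_a)+\sigma(j_c')\cdot\tau(j_c')}.\]
Therefore $f_{i+1}$ is $(2r_i+1)$-flat, with the linear maps
\begin{align*}
\mu^+&=\mu(j_0+j_1),\\
\sigma^+&=\big(\mu(j_1),\ \sigma(j_0+j_1),\ \sigma(j_0'+j_1')\big),\\
\tau^+&=\big(\mu(j_1'),\ \tau(j_0+j_1),\ \tau(j_0'+j_1')\big).\qedhere
\end{align*}
\end{proof}

It remains to bound $|X||Y|$ when $X,Y$ are nonempty and $f$ is constant on $X+Y$. We follow the conditioning argument of G\"o\"os, Lovett, Meka, Watson and Zuckerman \cite{GLMWZ}. Let $x$ and $y$ be independent and uniform on $X$ and $Y$, respectively. Split each of them into $4^h$ parts $x_i,y_i\in\F_2^B$, and put $Z_i=f_0(x_i+y_i)$. Then
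\begin{equation}\label{compose}
f(x+y)=Q_h(Z_1,\ldots,Z_{4^h}).
\end{equation}
For a set $M$ of indices, write $x_M=(x_i)_{i\in M}$. Call $M$ \emph{heavy} if there are values $\xi,\zeta$ such that
\[\mathbb P(x_M=\xi,\ y_M=\zeta)\ge2^{-(2B-b)|M|}.\]
The empty set is heavy. Fix a largest heavy set $M$ and corresponding values $\xi,\zeta$. The probability above is at most $2^{2N-2B|M|}/(|X||Y|)$, so
\begin{equation}\label{XY}
|X||Y|\le2^{2N-b|M|}.
\end{equation}

From now on we condition on $x_M=\xi$ and $y_M=\zeta$. Then $x$ and $y$ remain independent, and $Z_i$ is fixed for $i\in M$. Let $L$ be a nonempty set of indices disjoint from $M$, and let $\pi,\pi'$ be the probability vectors of $x_L,y_L$. Since $M\cup L$ is not heavy,
\[\|\pi\|_2^2\,\|\pi'\|_2^2\le\|\pi\|_\infty\|\pi'\|_\infty\le2^{-(2B-b)|L|}.\]
The symmetric matrix $(f_0(z+z'))_{z,z'\in\F_2^B}$ has eigenvalues $2^B\widehat{f_0}(j)$, so its norm is $2^{B-b}$. Applying its $|L|$-th tensor power to $\pi$ and $\pi'$, we obtain
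\[\Big|\mathbb E\prod_{i\in L}Z_i\Big|\le2^{(B-b)|L|}\|\pi\|_2\|\pi'\|_2\le2^{-b|L|/2}.\]
As $2^{-b/2}=4^{-h}/2$, the sum of these bounds over all nonempty $L$ is at most
\[(1+2^{-b/2})^{4^h}-1\le e^{1/2}-1<1.\]
Hence, for any signs $(s_i)_{i\notin M}$,
\[\mathbb P(Z_i=s_i\text{ for all }i\notin M)=\mathbb E\prod_{i\notin M}\frac{1+s_iZ_i}2>0.\]
Since \eqref{compose} is constant, fixing the variables indexed by $M$ makes $Q_h$ constant. Proposition \ref{prop-cert} gives $|M|\ge3^h$. By the choice of $h$,
\[b|M|\ge b\,3^h\ge2Kb\,2^h\ge K(r_h+1).\]
Together with \eqref{XY} and Proposition \ref{prop-flat}, this proves Lemma \ref{lem-key}.

\section{Concluding remarks}

Carlson, Kolla, Li, Mani, Sudakov and Trevisan \cite{CKLMST} conjectured that every $H$-free graph with $m$ edges and degeneracy $d$ has surplus $\Omega(m/\sqrt d)$. Since $d\le\sqrt{2m}$, Theorem \ref{thm-main} shows that this also fails for every $H$ of large degeneracy.

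For small bisections of $K_{s,t}$-free graphs, our two theorems match as $s\to\infty$. For Max-Cuts they leave a gap: by \cite{Yip} and Theorem \ref{thm-main}, the limiting exponent lies between $0.614$ and $2/3$. The proof of Lemma \ref{lem-trace} does not carry over, because the sign of the linear term in \eqref{square} is reversed for the least eigenvalue. It would be interesting to decide whether every $K_{s,t}$-free graph has surplus $\Omega(m^{2/3})$.

The constant $D(\epsilon)$ given by our proof is very large, and we have not tried to reduce it. In particular, we do not settle Conjecture \ref{conj-AKS} for $s=4$, or Conjecture \ref{conj-ABKS} for $H=K_4$. A natural next question is to find the smallest degeneracy of a graph $H$ for which Conjecture \ref{conj-ABKS} fails.

\end{document}
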